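\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\p{\partial}\def\eps{\varepsilon}
\def\U{\mathsf U}\def\C{\mathsf C}\def\V{\mathsf V}\def\c{\mathsf c}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cZ{\mathcal Z}\def\cO{\mathcal O}
\def\m{\mathfrak m}\def\fD{\mathfrak D}\def\tv{\tilde v}
\def\br#1{\langle#1\rangle}
\def\tn#1{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title[Implosion for the Boltzmann equation without cutoff]{Implosion for the Boltzmann equation without cutoff with inverse power law interactions in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

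\begin{document}
\begin{abstract}
We construct smooth solutions of the inhomogeneous Boltzmann equation without cutoff on $\T^d$ whose mass density becomes infinite in finite time. The result covers all hard potentials if $d\ge4$, Maxwell molecules if $d\geq5$, and every inverse power law if $d\ge7$. The initial data are local Maxwellians with arbitrarily small relative entropy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Model}
We study, for $x\in\T^d=\R^d/(2\pi\Z)^d$ and $v\in\R^d$, the equation
\begin{equation}\label{B}
Df:=\p_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(g,f)=\int_{\R^d\times\mathbb S^{d-1}}B\,(g'_*f'-g_*f)\,d\sigma\,dv_* .
\end{equation}
As usual $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The kernel is supported in $\theta\le\pi/2$, where
\begin{equation}\label{kernel}
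B=|v-v_*|^\gamma b(\cos\theta),\qquad \sin^{d-2}\theta\;b(\cos\theta)\simeq\theta^{-1-2s},\qquad 0<s<1 .
\end{equation}
The repulsive potential $|x|^{-p}$, $p>(d-1)/2$, gives such a kernel, with $2s=(d-1)/p$ and $\gamma=1-4s\in(-3,1)$.

The equilibrium is $\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. A \emph{classical solution} is a smooth solution all of whose derivatives decay faster than any power of $|v|$, uniformly on compact time intervals.

\subsection{Notations}
We set $\br v=(1+|v|^{2d})^{1/(2d)}$. The exponent $2d$ matters only in Proposition~\ref{tail}. The norm and scalar product of $L^2(\br v^{2k}dv)$ are $\|\cdot\|_k$ and $(\cdot,\cdot)_k$, and
\[
\fD_g(h)=\int B g_*(h'-h)^2d\sigma\,dv_*dv,\qquad \tn h^2=\fD_\mu(h)+\|h\|_{\gamma/2}^2,\qquad \tn h_k=\tn{\br v^kh}.
\]
We also use the norm of Gressman and Strain \cite{GS}: with $\mathrm d^2=|v-v'|^2+\frac14(|v|^2-|v'|^2)^2$,
\[
|g|_N^2=\|g\|_{\gamma/2+s}^2+\iint_{\mathrm d\le1}(\br v\br{v'})^{\frac{\gamma+2s+1}2}\,\frac{(g(v')-g(v))^2}{\mathrm d^{d+2s}}\,dv\,dv'.
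\]
The symbol $\p^\alpha$ denotes derivatives in $x$ at fixed $v$. Finally
\[
r_d=\frac{2\sqrt d}{\sqrt d+1},\qquad \gamma_d=\frac{r_d}{r_d-1}-d=\frac{2\sqrt d}{\sqrt d-1}-d .
\]

\subsection{Main results and known results}
\subsubsection{Boltzmann equation without cutoff}

\begin{thm}\label{main}
Let $d\ge4$ and assume \eqref{kernel} with $\max(\gamma_d,-d/2)<\gamma\le2$. There are $r\in(1,r_d)$ and smooth functions $\U:\R^d\to\R^d$, $\Theta:\R^d\to(0,\infty)$ with the following property. For every $\eta>0$ there are $T\in(0,\eta)$ and a smooth positive local Maxwellian $f_0$ such that:
\begin{enumerate}
\item $f_0=\mu$ for $|x|\ge\eta$, and $\iint (f_0\log(f_0/\mu)-f_0+\mu)\,dx\,dv\le\eta$;
\item equation \eqref{B} with datum $f_0$ has a unique classical solution on $[0,T)$, and it is nonnegative;
\item with $L=(r(T-t))^{1/r}$, locally uniformly in $y\in\R^d$,
\[
\Big\|f(t,Ly,L^{1-r}\,\cdot\,)-\mu\Big(\frac{\cdot-\U(y)}{\sqrt{\Theta(y)}}\Big)\Big\|_{d+2}\longrightarrow0\qquad\text{as }t\uparrow T .
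\]
\end{enumerate}
In particular $\int f(t,0,v)\,dv\sim\Theta(0)^{d/2}\,(r(T-t))^{-d(r-1)/r}\to\infty$.
\end{thm}

For inverse power laws the assumption reads as follows.
\begin{center}
\begin{tabular}{c|c|l}
$d$&range&in particular\\\hline
$4$&$\gamma>0$&all hard potentials\\
$5$&$\gamma>(\sqrt5-5)/2\approx-1.38$&Maxwell molecules, all $p\ge d-1$\\
$6$&$\gamma>\gamma_6\approx-2.62$&the Coulomb potential $p=d-2$\\
$\ge7$&$\gamma>-3$&every $p>(d-1)/2$
\end{tabular}
\end{center}

H\'erau, Tonon and Tristani \cite{HTT} quantified the short time smoothing of the linearized equation, and used it in \cite{HTT2} to build global solutions near $\mu$ in polynomially weighted spaces; see also \cite{GS,AMSY}. Far from equilibrium, Imbert and Silvestre \cite{IS} proved, for $d\geq2$ and $\gamma+2s\in[0,2]$, that solutions stay smooth as long as the mass, energy and entropy densities are bounded and no vacuum forms. Theorem~\ref{main} shows that these bounds can fail for kernels that come from an interaction potential, even for data close to $\mu$ in entropy.

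The closest results concern $\R^3$ and very hard potentials $\gamma\in(\sqrt3,2]$, which do not come from an inverse power law. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} introduced the lifting of an Euler implosion to a kinetic equation, in the Landau case. It was carried out for the Boltzmann equation by Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} with cutoff, and by Chen, Gualdani, Ji, Sun and Yang \cite{CGJSY} without cutoff. We follow the same scenario.

We stress that the case $d=3$, $\gamma\le1$ is not settled here. Indeed $\gamma_3=\sqrt3$, and by \cite{GHS} the known smooth implosions cannot be lifted below this value.

\subsubsection{Euler equations}
A radial isentropic self-similar flow of a monatomic gas has velocity $L^{1-r}\U(x/L)$ and sound speed $L^{1-r}\C(x/L)$. Write $\xi=|y|$, use the letter $\U$ also for the radial component, and set $\V=\xi+\U$. The Euler equations become
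\begin{equation}\label{ode}
(r-1)\U+\V\U'+d\,\C\C'=0,\qquad (r-1)\C+\V\C'+\frac{\C}d\Big(\U'+\frac{d-1}\xi\U\Big)=0 .
\end{equation}

\begin{thm}\label{prof}
Let $d\ge4$. For a sequence of exponents $r\uparrow r_d$, system \eqref{ode} has a radial solution which is smooth on $\R^d$ and satisfies:
\begin{enumerate}
\item $\C\simeq\br y^{1-r}$, and $|\nabla^j\U|+|\nabla^j\C|\lesssim\br y^{1-r-j}$ for all $j$;
\item for some $\xi_s>0$, $\min(\V',\V/\xi)>|\C'|$ on $[0,\xi_s]$ and $\V>\C$ on $(\xi_s,\infty)$.
\end{enumerate}
\end{thm}

Smooth implosions were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, whose analysis excludes the monatomic exponent $1+2/d$. For $d=3$ this exponent was treated in \cite{BCG}, and with $r\uparrow r_3$ by Shao, Wang, Wei and Zhang \cite{SWWZ}. These works study the Taylor coefficients at the sonic point. We use instead a rotation argument in the complex domain, which applies to all $d\ge4$ at once.

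\subsubsection{Strategy}
At distance $R$ from the singularity, the ratio of the collision time to the hydrodynamic time is $R^\delta$, where
\begin{equation}\label{delta}
\delta=(r-1)(d+\gamma)-r .
\end{equation}
If $\gamma>\gamma_d$, Theorem~\ref{prof} provides a profile with $\delta>0$.

We split the perturbation of the corresponding local Maxwellian into a Gaussian part and a polynomial part. This idea goes back to Caflisch \cite{Ca}; see \cite{GMM,HTT,DL}, and above all \cite{CGJSY}, where the polynomial part also receives the cubic velocity term and decays faster.

For $\gamma<1$, fast particles leave the hot core without colliding. We therefore use a polynomial weight which becomes independent of $x$ at large velocities. We also prove a trilinear estimate without loss of weight (Lemma~\ref{tri}), so that the solution comes from a single contraction on the whole time interval.

Other borrowed ideas are the control of finitely many unstable modes \cite{MRRS,BCG}, the weight of Lemma~\ref{escape}, in the spirit of \cite{CCSV}, and the combination \eqref{Fa}, of which a nonlinear version appears in \cite{JSWZZ}.

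\subsection{Outline of the paper}
Section~\ref{sE} is devoted to the Euler equations. In Section~\ref{sB} we prove Theorem~\ref{main}, except for the linear estimate on the Gaussian part, which occupies Section~\ref{sG}. The Appendix contains the collision estimates and two general lemmas.

\section{The Euler equations}\label{sE}

\subsection{Proof of Theorem~\ref{prof}}
The notations of this subsection are local to it.

\subsubsection*{Step 1: the phase plane}
For $1\le r\le r_d$ put
\[
\beta=1-\frac r2,\qquad\lambda=\frac{d-1}{d+1},\qquad \eps^2=\frac{d\beta^2-(1-\beta)^2}{d-1}.
\]
Then $0\le\eps\le\beta$, with $\eps=0$ only for $r=r_d$ and $\eps=\beta$ only for $r=1$. Write
\[
\V=\xi(\beta+X),\quad \C^2=(1+Z)\V^2,\quad g=(d-1)(X^2-\eps^2),\quad P=(d+1)(\beta-\lambda X).
\]
System \eqref{ode} becomes
\begin{equation}\label{VC}
d\,\V\C'/\C=P-\V',\qquad d\,\C\C'/\V=P-\V'+g/(\beta+X).
\end{equation}
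Hence $P-\V'=g/((\beta+X)Z)$. In the time variable defined by $\dot\xi=(\beta+X)^2Z\,\xi$ we obtain
\begin{equation}\label{XZ}
\dot X=(\beta+X)\big[d(\beta^2-X^2)Z-g\big],\qquad \dot Z=2(1+Z)\big[(1+\tfrac1d)g-(\beta+X)PZ\big].
\end{equation}
The nullclines of $X$ and of $Z$ are respectively
\[
Z_1(X)=\frac g{d(\beta^2-X^2)},\qquad Z_2(X)=\frac g{d(\beta+X)(\beta-\lambda X)} .
\]

\subsubsection*{Step 2: from the centre to the sonic point}
Set $X=\eps+(\beta-\eps)\phi$, so that
\[
\dot\phi=(\beta+X)\big[d(\beta+X)(1-\phi)Z-(d-1)(X+\eps)\phi\big].
\]
The system in $(\phi,Z)$ also makes sense at $r=1$. Let $q=(1+Z)^{-1}$ and multiply the vector field by $q$. Then $(\phi,q)=(1,0)$ is a saddle with eigenvalues $-4d\beta^2$ and $8\beta^2$. Let $\cO$ be the branch $q>0$ of its unstable manifold. On it
\[
1-\phi\sim\frac{(d-1)(\beta+\eps)}{2\beta(d+2)}\,q,\qquad \xi\frac{dq}{d\xi}=2q(1+O(q)).
\]
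Thus $q$ and $X$ are analytic in $\xi^2$, and $\cO$ yields a solution of \eqref{ode} which is smooth at $y=0$, with $\C(0)>0$.

The orbit starts in the region $\{0<\phi<1,\ Z_2<Z<Z_1\}$, where $\phi$ and $Z$ decrease. Both nullclines are nondecreasing in $\phi$, so this region is forward invariant. Therefore $\cO$ converges to the sonic point $\phi=Z=0$.

For $r<r_d$ the linearization at this point has nonnegative off-diagonal entries and two distinct negative eigenvalues. (At $r=1$ they are $-2$ and $1-d$; this is where we use $d\ge4$.) The slow eigenvector has positive components. The fast one has components of opposite signs if $r>1$, and spans the invariant axis $Z=0$ if $r=1$. So $\cO$ arrives along the slow direction, at a finite value $\xi=\xi_s$.

\subsubsection*{Step 3: analytic crossing is exceptional}
Call $r\in[1,r_d)$ \emph{regular} if, along $\cO$, $\phi$ extends as a holomorphic function of $Z$ near $Z=0$. We claim that the regular values contain no interval.

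The function $\psi=\phi/Z$ has a limit $\psi_0(r)$ and solves $Z\,d\psi/dZ=H(Z,\psi,r)$. Here $H$ is holomorphic near each $(0,\psi_0(r_0),r_0)$, vanishes at $(0,\psi_0(r),r)$, and $\p_\psi H>0$ there. So for $Z_0$ small and $r$ near $r_0$, $\psi$ stays close to $\psi_0(r_0)$ on $(0,Z_0]$. By Gronwall's lemma it also stays close when continued once around any circle $|Z|=\mathrm{const}\le Z_0$. By the removable singularity theorem, $r$ is regular if and only if
\[
\psi(Z_0e^{2\pi i},r)-\psi(Z_0,r)=0 .
\]
The left-hand side is analytic in $r$ near $r_0$. Hence, if an interval were regular, all of $[1,r_d)$ would be.

But at $r=1$ the system is $\dot\phi=d(1-\phi)Z-(d-1)\phi$, $\dot Z=-2Z(1+Z)$, and $\cO$ is given by
\[
1-\phi=\frac{d-1}2\,Z^{\frac{d-1}2}(1+Z)^{\frac12}\int_Z^\infty u^{-\frac{d+1}2}(1+u)^{-\frac32}\,du .
\]
For odd $d$ this contains a term $Z^{(d-1)/2}\log Z$, because no Taylor coefficient of $(1+u)^{-3/2}$ vanishes. For even $d$ it contains $Z^{(d-1)/2}$, with a coefficient proportional to $\Gamma(\frac{1-d}2)\Gamma(\frac{d+2}2)/\Gamma(\frac32)\neq0$. So $r=1$ is not regular, and the claim follows.

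\subsubsection*{Step 4: the rotation argument}
We now use $\eps^2$ as a small parameter; $\beta$ is an analytic function of it. We have $Z_1-Z_2=q_0\,X(X^2-\eps^2)$, where $q_0$ is analytic and positive near $X=\eps=0$. Define $\omega$ by $Z=Z_2+(Z_1-Z_2)\omega$. Then \eqref{XZ} gives
\begin{gather*}
X(X^2-\eps^2)\frac{d\omega}{dX}=\mathsf F(X,\omega,\eps^2),\\
q_0\mathsf F=\frac{2(1+Z)P}{d(\beta^2-X^2)}\,\frac\omega{1-\omega}-Z_2'-(Z_1-Z_2)'\omega .
\end{gather*}
The function $\mathsf F$ is holomorphic near $0$, with $\mathsf F(0)=0$ and $a_0:=\p_\omega\mathsf F(0)>0$. For small real $X$ and $\eps$, $\p_\omega\mathsf F$ has a positive lower bound on $-\frac12\le\omega<1$. Since $0<\omega<1$ on $\cO$, it follows that for $\eps=0$ we have $\omega\to0$ along $\cO$ as $X\to0$.

Introduce $\zeta$ by
\[
X^2=\frac{\eps^2}{1-e^{2\eps^2\zeta}}\qquad\Big(X^2=-\frac1{2\zeta}\ \text{ if }\eps=0\Big).
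\]
Then $d\omega/d\zeta=\mathsf F$, and $|X|^2\lesssim|\eps|^2+\operatorname{dist}(\zeta,i\pi\eps^{-2}\Z)^{-1}$. For real $\eps>0$ we work in the strip $0\le\im\zeta\le\pi/(2\eps^2)$. Its boundary ray $\zeta<0$ corresponds to $X>\eps$, and its top line to $0<X<\eps$. The sonic point is at $\re\zeta=-\infty$.

Fix $\omega_*>0$ small, then $\rho$ large, so that for small $\eps$
\[
|\p_\omega\mathsf F-a_0|\le a_0/10,\qquad|\mathsf F(X,0,\eps^2)|\le a_0\omega_*/10
\]
whenever $|\omega|\le\omega_*$ and $\zeta$ is at distance at least $\rho$ from $i\pi\eps^{-2}\Z$. In that region, along any ray of direction $e^{i\vartheta}$ with $|\vartheta-\pi|\le\pi/4$, the disc $|\omega|\le\omega_*$ is invariant and differences of solutions decay exponentially. This gives two solutions with values in the disc.

The first, $\omega_O$, is the orbit $\cO$. For $\rho$ large and $\eps$ small it lies in the disc at $\zeta=-\rho$. So it extends to the part of the strip to the left of the ray $\ell=-\rho+e^{3\pi i/4}\R_+$. Its value at $\zeta_0=-2\rho+i\rho\in\ell$ is holomorphic in $\eps^2$ near $0$.

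The second, $\omega_S$, is the limit as $j\to\infty$ of the solutions vanishing at $j+i\rho$. For real $\eps$ it is holomorphic in the part $\im\zeta\ge\rho$ of the strip. On each horizontal line it is the only solution that stays in the disc, so it is real on the top line. On the line $\im\zeta=\rho$ the construction also works for complex $\kappa=\eps^{-2}$ with $\re\kappa$ large, because this line then stays at distance at least $\rho$ from $i\pi\kappa\Z$. Consequently
\[
\Delta(\kappa)=(\omega_O-\omega_S)(\zeta_0)
\]
is bounded and holomorphic in a right half-plane.

Let $\kappa$ be real and let $\zeta_1$ be the point where $\ell$ meets the top line. Along $\ell$, the difference $\omega_O-\omega_S$ solves a linear equation whose coefficient is within $a_0/10$ of $a_0$. Therefore
\begin{equation}\label{rot}
(\omega_O-\omega_S)(\zeta_1)=\Delta(\kappa)e^{I(\kappa)},\qquad I\text{ continuous},\qquad\im I(\kappa)\gtrsim\kappa .
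\end{equation}
Suppose that this number is real. Then $\omega_O$ is real on both boundary rays near $\re\zeta=-\infty$. By Schwarz reflection it is a bounded holomorphic function of $e^{2\eps^2\zeta}=1-\eps^2/X^2$ in a punctured disc. Hence it is holomorphic at $X=\eps$, and $r$ is regular. In particular $\Delta\not\equiv0$, by Step~3.

If \eqref{rot} were never a positive real number for $\kappa\ge\kappa_0$, its argument would change by at most $2\pi$ between consecutive real zeros of $\Delta$. Lemma~\ref{nev} would then give $\im I(\kappa)=o(\kappa)$, a contradiction. So there are arbitrarily small $\eps>0$ for which $\omega_O$ is holomorphic at $X=\eps$ and $\omega_O>\omega_S$ on the top line. Fix such an $\eps$.

Along $\cO$, the derivative $d\log\xi/dZ=(\beta+X)^2Z/\dot Z$ is analytic and negative at $Z=0$. Thus $(\U,\C)$ continues analytically across $\xi_s$, and $Z'(\xi_s)<0$.

\subsubsection*{Step 5: from the sonic point to infinity}
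For $0<X<\eps$ we have $Z_1<Z_2<0$, and both nullclines are increasing. As $\xi$ increases beyond $\xi_s$, we have $Z<0$ and $X$ decreases as long as $\omega_O<1$. By the lower bound on $\p_\omega\mathsf F$, the difference $\omega_O-\omega_S$ grows exponentially with $\re\zeta$. So $\omega_O$ reaches $1$ at some $X\in(0,\eps)$.

From then on $Z<Z_1$. Thus $Z$ decreases and $X$ increases with $\xi$, until $X$ passes $\eps$. It cannot come back, since $\xi X'=d(\beta-\eps)>0$ on $\{X=\eps,\ Z<0\}$.

Let $J=(1+\frac1d)g-(\beta+X)PZ$. It is affine in $Z$. For $X>\eps$ it is positive at $Z=0$, and at $Z=-1$ it equals
\[
(1-\tfrac1d)X^2+2\beta X+(1+\tfrac1d)(1-\beta)^2 .
\]
So $Z$ keeps decreasing, and $J\gtrsim1+X^2$ on the rest of the orbit. In the variable $u=-\log(1+Z)$,
\[
\frac{dX}{du}=\frac{\beta+X}{2J}\Big[(1-\beta)^2-X^2-d(\beta^2-X^2)e^{-u}\Big],\qquad\frac{d\log\xi}{du}=\frac{(\beta+X)^2|Z|}{2J}.
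\]
The solution is global in $u$, and $X\to1-\beta$, $\xi\to\infty$. Hence $\V>\C>0$ on $(\xi_s,\infty)$, and $W=(\U/\xi,\C/\xi)\to0$.

Near $0$, $W$ solves an analytic autonomous system $\xi W'=-rW+O(|W|^2)$, whose second equation is divisible by $W_2$. This proves (1).

\subsubsection*{Step 6: the inequality on $[0,\xi_s]$}
On $(0,\xi_s)$ we have $X'<0$, that is $\V'<\V/\xi$, and $\C'>0$ by \eqref{VC}. It remains to prove $\V'>\C'$. This holds at $0$, where $\V'=2\beta$ and $\C'=0$. It holds at $\xi_s$, because $Z'(\xi_s)<0$. In between, with $m=\V/\C\in(0,1)$,
\[
\V'-\C'=P\Big(1-\frac{Z_2}Y\Big),\qquad Y=\frac{(d+1)(1-m^2)}{m(1+dm)} .
\]
Consider a first point where $\V'=\C'$. There $\xi m'/m=\V'(1-m)/(\beta+X)\le1-m$. Since $0<-m\,\p_m\log Y\le2/(1-m^2)$, we get $-\xi(\log Y)'\le2$.

Adding the two identities \eqref{VC} and using $m+1/m\ge2$ gives, at the same point,
\[
\V'\le\beta-\lambda X+\frac{\lambda X^2}{2(\beta+X)}\le\beta-\frac34\lambda X .
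\]
So $-\xi X'=\beta+X-\V'\ge(1+\frac34\lambda)X$. Moreover $\p_X\log Z_2\ge\frac2X-\frac1{\beta+X}\ge\frac3{2X}$. Therefore
\[
-\xi(\log Z_2)'\ge\tfrac32(1+\tfrac34\lambda)>2 .
\]
Thus $Z_2/Y$ is strictly decreasing at the first point where it reaches $1$ from below, which is impossible. \qed

\subsection{The background and the linearized system}
We fix a profile with $\delta>0$, and set $\Theta=d\,\C^2/(d+2)$. We also fix $\eta\in(0,1)$. From now on the singular time is $0$, the initial time is $t_0<0$, and
\[
L=(-rt)^{1/r},\qquad y=x/L,\qquad\tau=-\log L .
\]
Constants may depend on $\eta$ but not on $t_0$, and $o(1)$ refers to the limit $t_0\to0$.

Let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le\eta/2$ and to $0$ for $|x|\ge\eta$. Define
\begin{gather*}
u=\chi L^{1-r}\U(y),\qquad\c=\chi L^{1-r}\C(y)+(1-\chi)\sqrt{1+2/d},\\
\vartheta=\frac{d\,\c^2}{d+2},\qquad\bar v=\frac{v-u}{\sqrt\vartheta},\qquad M=\mu(\bar v).
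\end{gather*}
Let $R>0$ be such that $R^2-L^2$ is a fixed smooth function on $\T^d$, equal to $|x|^2$ for $|x|\le1$ and positive elsewhere. Theorem~\ref{prof} and the Euler equations give $\c\simeq R^{1-r}$ and
\[
|\p^\alpha(u,\c)|+R^r|\p^\alpha\p_t(u,\c)|\lesssim R^{1-r-|\alpha|},\qquad|\nabla R|+R^{r-1}|\p_tR|\lesssim1 .
\]
Since $R\ge L$ and $|dt|=L^{r-1}|dL|$,
\begin{equation}\label{negl}
\int_{t_0}^0\sup_xR^{\delta-r}\,dt=o(1).
\end{equation}

Let $e=(1,\bar v,(|\bar v|^2-d)/\sqrt{2d})$ and $\m F=\vartheta^{-d/2}\int eF\,dv$. The Euler equations say that $\m DM=0$ for $|x|\le\eta/2$. For $a(t,x)\in\R^{d+2}$, the linearized Euler operator is
\[
\cP a:=\m D(Me\cdot a)=\p_ta+\cA^j\p_ja+\mathcal Ba,\qquad\cA^j=u_j+\c E^j .
\]
The $E^j$ are constant symmetric matrices, $n_jE^j$ has eigenvalues $0$ and $\pm|n|$, and $|\p^\alpha\mathcal B|\lesssim R^{-r-|\alpha|}$. We write $|a|_j^2=\sum_{|\alpha|\le j}R^{2|\alpha|}|\p^\alpha a|^2$.

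By the \emph{exact background} we mean the one on $\R^d$ with $\chi\equiv1$ and $R^2=L^2+|x|^2$.

\begin{lem}\label{escape}
For either background there are $\eta_0>0$ and $\Phi\simeq R$, with $|\nabla\Phi|+R^{r-1}|\p_t\Phi|\lesssim1$, such that the following holds for $t_0$ small. If $w$ is a fixed power of $R$, $j\ge1$ and $\cP a=0$, then
\begin{equation}\label{damp}
\frac d{dt}\int w^2\Phi^{2j}|\nabla^ja|^2\le\int w^2R^{-r}\Big[(C_0-2j\eta_0)\Phi^{2j}|\nabla^ja|^2+C_j|a|_{j-1}^2\Big],
\end{equation}
where $C_0$ does not depend on $j$.
\end{lem}

\begin{proof}
We first construct $\Phi$ such that
\begin{equation}\label{esc}
(\p_t+u\cdot\nabla)\log\Phi+\c|\nabla\log\Phi|+\max_{|n|=1}(-n\cdot\nabla u\,n)+|\nabla\c|\le-3\eta_0R^{-r}.
\end{equation}
We have $\p_t(L/R)^r=-rR^{-r}(1+O((L/R)^r))$ and $\c|\nabla(L/R)^r|\lesssim(L/R)^rR^{-r}$. So, for $\Lambda$ large, $\Phi=R\exp(\Lambda(L/R)^r)$ works wherever $L/R$ is below a fixed threshold.

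Where $|y|$ is bounded, take $\Phi=L\varphi(\xi)$ and $\mathsf p=(\log\varphi)'$. Then \eqref{esc} amounts to
\[
\V\mathsf p+\C|\mathsf p|<\min(\V',\V/\xi)-|\C'| .
\]
By Theorem~\ref{prof}, $\mathsf p=0$ works near $[0,\xi_s]$, and a very negative $\mathsf p$ works on any compact subset of $(\xi_s,\infty)$. The condition is convex in $\mathsf p$, so a partition of unity glues the three choices.

Now differentiate $\cP a=0$ $j$ times, and set $z=\nabla^{j-1}a$, $\psi=w\Phi^j$. Apart from terms bounded by the $C_0$ and $C_j$ terms, the left-hand side of \eqref{damp} is
\[
2j\int\psi^2\Big[\p_iz\cdot(\p_t\log\Phi+\cA^l\p_l\log\Phi)\,\p_iz-\p_iu_l\,\p_iz\cdot\p_lz-\p_i\c\;\p_iz\cdot E^l\p_lz\Big].
\]
Put $\varpi^4=|\nabla\c|^2+\eta_0^2R^{-2r}$. By Plancherel's theorem, $\|E^l\p_l(\psi\varpi z)\|_{L^2}\le\|\nabla(\psi\varpi z)\|_{L^2}$. So the integral of the last term is at most $\int\psi^2(|\nabla\c|+2\eta_0R^{-r})|\nabla z|^2$, up to lower order terms. We conclude with \eqref{esc}.
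\end{proof}

We shall use the weights
\[
w=R^{-\delta/4-d/2},\qquad w_0=L^\kappa R^{-3\delta/4-d/2},\qquad 0<2\kappa<\min(r,\delta/4).
\]
We fix $n\ge2d+2$ such that $C_0-2(n-1)\eta_0\le-1$, both for $w$ on $\T^d$ and for $R^{-3\delta/4-d/2}$ on $\R^d$.

For the exact background, set $\tilde a(\tau,y)=L^{\kappa-3\delta/4}a(t,Ly)$. Then $\int w_0^2|a|_{n-1}^2\,dx$ is the square of the norm of $\tilde a$ in a fixed weighted Sobolev space $\mathcal X$.

\begin{lem}\label{dich}
One can choose $\kappa$, a finite rank projection $\pi$ of $\mathcal X$, and a subspace $\cZ\subset C_c^\infty$ which $\pi$ maps bijectively onto its range, with the following property. Let $\cP a=S$ on $[t_0,t_1)\times\R^d$ for the exact background, with initial value $\tilde a_0+z$, $z\in\cZ$. Assume that either $t_1<0$ and $\pi\tilde a=0$ at time $t_1$, or $t_1=0$ and $\tilde a$ is bounded in $\mathcal X$. Then, uniformly in $t_0$ and $t_1$,
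\[
|z|^2+\sup_t\int w_0^2|a|_{n-1}^2+\iint w_0^2L^{-r}|a|_{n-1}^2\lesssim\|\tilde a_0\|_{\mathcal X}^2+\iint w_0^2L^r|S|_{n-1}^2 .
\]
\end{lem}

\begin{proof}
In the variables $(\tau,y)$, the equation $\cP a=0$ is an autonomous symmetric hyperbolic system. It defines a strongly continuous semigroup $\mathsf S(\tau)$ on $\mathcal X$.

The quantity $\mathcal E=\int w_0^2(\Phi^{2n-2}|\nabla^{n-1}a|^2+|a|^2)$ is equivalent to $\|\tilde a\|^2_{\mathcal X}$. By \eqref{damp} and $d\tau=L^{-r}dt$,
\[
\frac{d\mathcal E}{d\tau}\le-2\kappa\mathcal E+C\int w_0^2\br y^{-r}|a|_{n-2}^2 .
\]
The last term is a compact quadratic form on $\mathcal X$. Hence $\|\mathsf S(\tau)\tilde a\|^2\le Ce^{-2\kappa\tau}\|\tilde a\|^2+q_\tau(\tilde a)$ with $q_\tau$ compact, and the essential spectral radius of $\mathsf S(1)$ is at most $e^{-\kappa}$.

Changing $\kappa$ multiplies $\mathsf S(1)$ by a scalar. So we can choose $\kappa$ such that $\mathsf S(1)$ has no spectrum on the unit circle. Let $\pi$ be the spectral projection for the exterior of the unit disc; $\cZ$ exists by density.

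Apply Duhamel's formula backward from $t_1$ to $\pi\tilde a$. This bounds $\pi\tilde a$, and in particular $z$. Then apply it forward to $(1-\pi)\tilde a$. Both kernels decay exponentially, and Young's inequality in $\tau$ gives the result.
\end{proof}

\section{The Boltzmann equation without cutoff}\label{sB}

\subsection{Functional spaces and splitting}
Let $\tv=R^{r-1}v$ and $\nu=R^{-r-\delta}$. By \eqref{delta}, $Q$ acquires the factor $\nu$ when it is written in the variable $\tv$. In that variable $M$ stays in a compact family of Maxwellians. We set $\cL F=Q(M,F)+Q(F,M)$.

\subsubsection*{Polynomial part}
At each $(t,x)$, the norms $\|\cdot\|_k$ and $\tn\cdot_k$ are now taken in the variable $\tv$. The dual norm of $\tn\cdot_k$ with respect to $(\cdot,\cdot)_k$ is $\tn\cdot_k^*$. With $k_1$ from Lemma~\ref{diss}, take $K\ge k_1+d+10$ and
\[
K_\alpha=K+\frac{n-|\alpha|}{r-1},\qquad A=(r-1)\Big(K_0+\frac d2\Big),
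\]
where $K$ is so large that $A\ge r+2\delta+d$. Let $\|h\|_{(n)}^2=\sum_{|\alpha|\le n}R^{2|\alpha|}\|\p^\alpha h\|_{K_\alpha}^2$, and define $\tn h_{(n)}$ and $\tn h^*_{(n)}$ in the same way. With integrals over $[t_0,0)$ and $\T^d$, we put
\begin{gather*}
\|h\|_\cT^2=\sup_t\int R^{-2A}\|h\|_{(n)}^2+\iint R^{-2A}\nu\tn h_{(n)}^2,\\
\|S\|_{\cT'}^2=\iint R^{-2A}\nu^{-1}\big(\tn S_{(n)}^*\big)^2 .
\end{gather*}

\subsubsection*{Gaussian part}
Let $|F|$ and $|F|_N$ be the $L^2$ and $N$ norms of $F/\sqrt M$ in the variable $\bar v$. Let $\br{\cdot,\cdot}$ be the scalar product of $|\cdot|$, and $|\cdot|_{N'}$ the dual norm of $|\cdot|_N$. An index $j$ means that we sum $R^{2|\alpha|}|\p^\alpha F|^2$ over $|\alpha|\le j$, as for $|a|_j$.

We always write $F=Me\cdot a+G$ with $a=\m F$. Every $\p^\alpha G$ then satisfies $\m\p^\alpha G=0$. We put
\begin{gather*}
\|F\|_\cG^2=\sup_t\int\big(w^2|F|_n^2+w_0^2|a|_{n-1}^2\big)+\iint w^2\nu|G|_{N,n}^2,\\
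\|S\|_{\cG'}^2=\inf\iint\Big(w^2\nu^{-1}|S_1|_{N',n}^2+R^{r-3\delta/2-d}|S_2|_n^2\Big),
\end{gather*}
where the infimum is over $S=S_1+S_2$ with $\m S_1=0$.

\subsubsection*{Splitting}
We look for $f=M+F+h$, where
\begin{align}
DF-\cL F+\varsigma F&=-DM+Q(F^\flat,F^\flat)+\nu\chi_*h,\label{eqF}\\
Dh-\cL h+\nu\chi_*h&=\varsigma F+Q(F,F)-Q(F^\flat,F^\flat)+Q(F+h,h)+Q(h,F).\label{eqh}
\end{align}
The sum of these equations is \eqref{B}. The three auxiliary objects are as follows.
\begin{itemize}
\item $\chi_*=\chi_*(\tv)\ge0$ is a large test function, chosen in Proposition~\ref{tail}.
\item $\varsigma=R^A\br\tv^{2\ell}$, where $\delta(2\ell-3)\ge2(3-\gamma)(A+r+1)$.
\item $F^\flat=\chi_0(R^{\epsilon_*}\tv)F$, where the test function $\chi_0$ equals $1$ near $0$, and $\epsilon_*>0$ is chosen in Lemma~\ref{bil}.
\end{itemize}

\subsection{Study of the polynomial part}

\begin{prop}\label{tail}
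For a suitable $\chi_*$ and $t_0$ small, the problem $Dh-\cL h+\nu\chi_*h=S$, $h(t_0)=h_0$, has a unique solution in $\cT$, and
\[
\|h\|_\cT^2\lesssim\int R^{-2A}\|h_0\|_{(n)}^2+\|S\|_{\cT'}^2 .
\]
\end{prop}

\begin{proof}
Let $m_\alpha=(R^{2d(1-r)}+|v|^{2d})^{K_\alpha/(2d)}$. The exponents were chosen so that
\[
\int m_\alpha^2|\p^\alpha h|^2dv=R^{2|\alpha|-2A}\|\p^\alpha h\|_{K_\alpha}^2 .
\]
The weight depends very little on $(t,x)$ when $\tv$ is large: for every $\epsilon>0$,
\begin{equation}\label{Dm}
|D\log m_\alpha|\lesssim R^{-r}\br\tv^{1-2d}\le R^{-r}\br\tv^{\gamma/2}\le\epsilon\nu\br\tv^\gamma+C_\epsilon R^{\delta-r}.
\end{equation}
By Lemma~\ref{diss} we can choose $\chi_*$ such that $(\cL h-\nu\chi_*h,h)_k\le-c\nu\tn h_k^2$ for every $k=K_\alpha$. Lemma~\ref{lions} and difference quotients in $x$ then give a unique solution, with the required regularity, on compact time intervals.

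For $\beta\ne0$, the function $R^{|\beta|}\p^\beta M$ is bounded in the Schwartz class of the variable $\tv$, and $K_\alpha\le K_{\alpha-\beta}$. So Lemma~\ref{tri} gives
\[
R^{|\alpha|}\tn{[\p^\alpha,\cL-\nu\chi_*]h}_{K_\alpha}^*\lesssim\nu\sum_{\beta<\alpha}R^{|\beta|}\tn{\p^\beta h}_{K_\beta}.
\]
Add the energy identities for $m_\alpha\p^\alpha h$, with coefficients decreasing fast enough in $|\alpha|$. The commutators are absorbed by the dissipation at lower orders. We conclude with \eqref{Dm} and \eqref{negl}.
\end{proof}

\subsection{Linear estimate for the Gaussian part}
For $z\in\cZ$, let $a^z(x)=L_0^{3\delta/4-\kappa}z(x/L_0)$, where $L_0=L(t_0)$. The next result is proved in Section~\ref{sG}.

\begin{prop}\label{gauss}
For $t_0$ small there is a linear map $(F_0,S)\mapsto(z,F)\in\cZ\times\cG$ such that
\[
DF-\cL F+\varsigma F=S,\qquad F(t_0)=F_0+Me\cdot a^z,
\]
and $|z|^2+\|F\|_\cG^2\lesssim\int(w^2+w_0^2)|F_0|_n^2+\|S\|_{\cG'}^2$.
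\end{prop}

\subsection{Study of the remaining terms}

\begin{lem}\label{bil}
We have
\[
\|DM\|_{\cG'}=o(1),\qquad\|\varsigma F\|_{\cT'}\le o(1)\|F\|_\cG,\qquad\|\nu\chi_*h\|_{\cG'}\le o(1)\|h\|_\cT .
\]
Moreover, for $\epsilon_*$ small,
\begin{gather}
\|Q(F^\flat,\tilde F^\flat)\|_{\cG'}+\|Q(F,\tilde F)-Q(F^\flat,\tilde F^\flat)\|_{\cT'}\lesssim\|F\|_\cG\|\tilde F\|_\cG,\label{b1}\\
\|Q(F+h,\tilde h)\|_{\cT'}+\|Q(\tilde h,F+h)\|_{\cT'}\lesssim(\|F\|_\cG+\|h\|_\cT)\|\tilde h\|_\cT .\label{b2}
\end{gather}
\end{lem}

\begin{proof}
The function $DM/M$ is a cubic polynomial in $\bar v$, with coefficients of size $R^{-r}$. The macroscopic part of $DM$ is bounded and supported in $\eta/2\le|x|\le\eta$. Hence $\|DM\|_{\cG'}^2\lesssim|t_0|+\iint R^{\delta/2-r-d}=o(1)$. By the choice of $A$, the next two bounds hold with $o(1)=C|t_0|^{1/2}$.

At a fixed time, cover $\T^d$ with bounded overlap by balls of radius comparable to $R$, on each of which $R$ is comparable to a constant. On such a ball, denote by $\mathsf e(F)$, $\mathsf d(G)$, $\mathsf e(h)$, $\mathsf d(h)$ the quadratic means of $|F|_n$, $|G|_{N,n}$, $\|h\|_{(n)}$, $\tn h_{(n)}$. Then
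\begin{equation}\label{loc}
\mathsf e(F)\lesssim R^{\delta/4}\|F\|_\cG,\qquad\mathsf e(h)\lesssim R^{A-d/2}\|h\|_\cT,
\end{equation}
and the quadratic mean of $|a|_{n-1}$ is $O(L^{-\kappa}R^{3\delta/4}\|F\|_\cG)$.

The polynomial norms at different points of the ball are uniformly equivalent, by Lemma~\ref{dir}. So the Sobolev embedding applies to them, at the cost of $d$ derivatives. By Lemma~\ref{GSl}, $\|F\|_k\lesssim|F|$ and $\tn F_k\lesssim|F|_N$ for every $k$.

\smallskip\noindent\emph{Proof of \eqref{b2}.}
Apply the Leibniz rule and Lemma~\ref{tri}. In each product, one factor is measured in $\|\cdot\|_{k_0}$. If it carries at most $d$ derivatives, we bound it in $L^\infty_x$. Otherwise the other factor carries at most $|\alpha|-d$ derivatives, and we bound that one in $L^\infty_x$. No weight is lost, since $K_\alpha$ decreases with $|\alpha|$. The mean of $\nu^{-1}(\tn Q^*_{(n)})^2$ is thus bounded by
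\[
C\nu\Big[\big(\mathsf e(F)^2+\mathsf e(h)^2\big)\mathsf d(\tilde h)^2+\big(\mathsf d(G)^2+\mathsf d(h)^2\big)\mathsf e(\tilde h)^2\Big].
\]
Multiply by $R^{d-2A}$, use \eqref{loc} for all the factors $\mathsf e$, sum over the balls and integrate in time.

\smallskip\noindent\emph{Proof of \eqref{b1}.}
The function $F-F^\flat$ is supported in $|\tv|\gtrsim R^{-\epsilon_*}$. So, in comparison with $|F|_n$ and $|F|_{N,n}$, its polynomial norms gain any power of $R$. The argument above then bounds the second term in \eqref{b1}.

For the first term, note that $\m Q(F^\flat,\tilde F^\flat)+\m Q(\tilde F^\flat,F^\flat)=0$. Only this symmetric combination occurs in \eqref{eqF}, and in \eqref{b1} we understand $Q(F^\flat,\tilde F^\flat)$ as the symmetrized expression, in both terms. It is then an admissible $S_1$.

We apply the Sobolev embedding to $\p^\beta F^\flat/\sqrt M$, with values in $L^2$ or $N$. Differentiating $M^{-1/2}$ produces polynomials in $\bar v$. On the support of $F^\flat$ these are multipliers of norm $O(R^{-C\epsilon_*})$, by Lemma~\ref{GSl}. Likewise $|G^\flat|\lesssim R^{-C\epsilon_*}|G|_N$. Fix $\epsilon_*$ so that the total loss is at most $R^{-\delta/8}$.

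We use \eqref{G1} and bound the factor with fewer derivatives in $L^\infty_x$; recall that $n/2+d\le n-1$. The mean of $\nu^{-1}|Q|_{N',n}^2$ is then at most
\begin{multline*}
C\nu R^{-\delta/4}\Big[\mathsf e(F)^2\mathsf d(\tilde G)^2+\mathsf d(G)^2\mathsf e(\tilde F)^2\\
+L^{-2\kappa}R^{3\delta/2}\big(\|F\|_\cG^2\,\mathsf e(\tilde F)^2+\|\tilde F\|_\cG^2\,\mathsf e(F)^2\big)\Big].
\end{multline*}
Multiply by $w^2R^d$ and sum. The first two terms are controlled by \eqref{loc} and the dissipation. The last one has the coefficient $L^{-2\kappa}R^{\delta/4-r}$, whose supremum in $x$ is integrable in time because $2\kappa<\min(r,\delta/4)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\subsubsection*{Construction}
We solve \eqref{eqF}--\eqref{eqh} with
\[
h(t_0)=0,\qquad F(t_0)=M(\exp(e\cdot a^z)-1).
\]
Given $(z,F,h)$, insert it in the right-hand sides and in $F_0=M(\exp(e\cdot a^z)-1-e\cdot a^z)$. Propositions~\ref{tail} and~\ref{gauss} produce a new triple. In the norm of Proposition~\ref{gauss}, $F_0$ is $O(|z|^2)$, with Lipschitz constant $O(|z|)$. By Lemma~\ref{bil}, for $t_0$ small the map is a contraction on a small ball of $\cZ\times\cG\times\cT$, and its fixed point has norm $o(1)$.

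Then $f=M+F+h$ solves \eqref{B} on $[t_0,0)$. Its datum $f_0=M\exp(e\cdot a^z)$ is a smooth local Maxwellian, equal to $\mu$ for $|x|\ge\eta$. By \eqref{loc} and the Sobolev embedding, at every $(t,x)$,
\begin{equation}\label{close}
\|f-M\|_K\le o(1)R^{\delta/4}.
\end{equation}
After a translation in time, this gives assertion (3).

We have $f_0\lesssim1$ and $\int f_0\br v^2dv\lesssim|x|^{-(d+2)(r-1)}$ for $|x|\le\eta$, with constants independent of $\eta$. Since $(d+2)(r_d-1)<d$, the relative entropy tends to $0$ with $\eta$. Starting from a smaller $\eta$ gives assertion (1).

\subsubsection*{Smoothness}
We use the parameter trick of Angenent \cite{An}. Restrict $\cT$ to $[t_0,t_1]$ with $t_1<0$; it then contains $f$. Let $\mathsf R(h_0,S)$ be the solution operator of Proposition~\ref{tail}. Solutions of \eqref{B} with datum $g_0$ are the zeros of the smooth map
\[
g\longmapsto g-\mathsf R\big(g_0,\;Q(g,g)-\cL g+\nu\chi_*g\big).
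\]
Its differential at $f$ is
\[
g\longmapsto g-\mathsf R\big(0,\;Q(f-M,g)+Q(g,f-M)\big)-\mathsf R(0,\nu\chi_*g).
\]
The second term is small by \eqref{b2}. The third is a Volterra perturbation, since $\|\nu\chi_*g\|_{\cT'}^2\le C(t_1)\iint R^{-2A}\|g\|_{(n)}^2$. So the differential is invertible, and near $f$ the solution depends smoothly on its datum.

The Galilean transforms $f(t,x+x_0+(t-t_0)v_0,v+v_0)$ are solutions, and they depend continuously on $(x_0,v_0)$ in $\cT$. Their data depend smoothly on $(x_0,v_0)$. Hence so do the solutions themselves. Therefore all derivatives of $f$ in $(x,v)$ are continuous and $O(\br v^{-K})$ on $[t_0,t_1]$, and $f$ is $C^1$ in time.

\subsubsection*{Positivity}
Let $g=\min(f,0)$ and $f_+=f-g$. Then
\[
Q(f,f)=Q(f,g)+Q(g,f_+)+Q(f_+,f_+).
\]
Test the equation against $m^2g$, where $m=(R^{1-r}\br\tv)^{k_1}$; note that $D\log m$ is bounded on $[t_0,t_1]$. Since $f_+g=0$, the last term contributes $\int Bf_{+*}f_+(m^2g)'\le0$. By \eqref{close}, Lemma~\ref{diss} applies to the first two terms. Gronwall's lemma gives $g=0$.

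\subsubsection*{Decay}
For $q\ge2$ and $j\ge1$, define $\Psi$ by $\Psi''(E)=\min(1+E,j)^{q-2}$ and $\Psi(0)=\Psi'(0)=1$. We have
\[
|v'|^2=\cos^2\tfrac\theta2\,|v|^2+\sin^2\tfrac\theta2\,|v_*|^2+Y\sin\theta,
\]
where $|Y|\le|v||v_*|$ and $Y$ is odd in the azimuth of $\sigma$. Convexity and Taylor's formula give, for $|v_*|\le|v|$ and uniformly in $j$,
\begin{multline*}
\int b\,\big[\Psi(|v'|^2)+\Psi(|v'_*|^2)-\Psi(|v|^2)-\Psi(|v_*|^2)\big]d\sigma\\
\le C|v|^2|v_*|^2\Psi''(2|v|^2)\le C|v_*|^2\br v^{-2}\Psi(|v|^2).
\end{multline*}
As $\gamma\le2$ and $f\ge0$, we get $\frac d{dt}\iint f\Psi\le C(t_1,q)\iint f\Psi$. Letting $j\to\infty$, all moments of $f$ are bounded in $L^1_{x,v}$ on $[t_0,t_1]$. By interpolation with the bounds on derivatives, $f$ is of Schwartz class in $v$, uniformly in $x$. The equation gives the same for its time derivatives, so $f$ is classical.

\subsubsection*{Uniqueness}
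If $\tilde f$ is another classical solution, then $g=\tilde f-f$ solves $Dg=Q(f,g)+Q(g,\tilde f)$. By \eqref{close} and continuity, Lemma~\ref{diss} applies for a short time after any time at which $g=0$. Testing against $m^2g$ shows that $g=0$ throughout. \qed

\section{Proof of Proposition~\ref{gauss}}\label{sG}

\subsection{Solutions on compact time intervals}
Fix $t_1<0$ and any datum with $\int|F(t_0)|_n^2<\infty$. The function $g=F/\sqrt M$ solves an equation to which Lemma~\ref{lions} applies, with $\mathcal V=N\cap L^2(\br v^{2\ell}dv)$. Indeed, the collision form is bounded and nonnegative by Lemma~\ref{GSl}, and $\varsigma$ dominates the cubic polynomial $D\log M$.

To obtain regularity in $x$, note that the same equation is also well posed in the polynomial space with norm $\tn\cdot_K+\|\cdot\|_{K+\ell}$. There its coefficients are smooth in $x$, so difference quotients show that $\p^\alpha F$ exists in that space for $|\alpha|\le n$.

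By induction on $|\alpha|$ and Lemma~\ref{GSl}, the differentiated equation has a source which is admissible in the Gaussian space. By Lemma~\ref{GSl} again, the Gaussian space and its space of sources embed in the polynomial ones. Uniqueness in the polynomial space shows that $\p^\alpha F/\sqrt M\in L^2_{t,x}\mathcal V$.

\subsection{The Lyapunov functional}
Write $S=S_1+S_2$ with $\m S_1=0$. Since $\cL F=\cL G$ and $\m\p_tG=0$,
\begin{equation}\label{macro}
\cP a=\m(S_2-\varsigma F)-\m(v\cdot\nabla G).
\end{equation}
For $|\alpha|=j\le n$ we introduce
\begin{equation}\label{Fa}
F_\alpha=Me\cdot\p^\alpha a+\p^\alpha G,\qquad|F_\alpha|^2=|\p^\alpha a|^2+|\p^\alpha G|^2 .
\end{equation}
We compute $DF_\alpha$ in two ways. First, $\m DF_\alpha=\cP\p^\alpha a+\m(v\cdot\nabla\p^\alpha G)$. Comparing with \eqref{macro},
\begin{equation}\label{mFa}
\m DF_\alpha=-[\p^\alpha,\cP]a+\p^\alpha\m(S_2-\varsigma F)-[\p^\alpha,\m](v\cdot\nabla G).
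\end{equation}
Second, $F_\alpha=\p^\alpha F-\sum_{\beta<\alpha}\binom\alpha\beta\p^{\alpha-\beta}(Me)\cdot\p^\beta a$. Using \eqref{macro} to eliminate $\p_t\p^\beta a$, we get
\begin{equation}\label{DFa}
DF_\alpha=\p^\alpha(\cL G-\varsigma F+S)+E_\alpha,\qquad R^j|E_\alpha|_{N'}\lesssim R^{-r}|F|_j+|S_2|_j .
\end{equation}
No derivative of order $j+1$ appears on the right of \eqref{mFa} or \eqref{DFa}. In particular the energy identity of Lemma~\ref{lions} applies to $F_\alpha/\sqrt M$. With $\psi=w\Phi^j$ it reads
\begin{multline}\label{en}
\frac d{dt}\int\psi^2|F_\alpha|^2=\int\psi^2\Big[2\,\p^\alpha a\cdot\m DF_\alpha+2\br{DF_\alpha,\p^\alpha G}\\
+\Big\langle D\log\frac{\psi^2}{\vartheta^{d/2}M}\;F_\alpha,F_\alpha\Big\rangle\Big].
\end{multline}
Sum over $|\alpha|=j$ with the multinomial coefficients, and call $\mathcal E_j$ the resulting energy. Put
\[
\cD_j=\int w^2\sum_{|\alpha|\le j}R^{2|\alpha|}\big(\nu|\p^\alpha G|_N^2+|\varsigma^{1/2}\p^\alpha G|^2\big),\qquad\cD_{-1}=0 .
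\]
We insert \eqref{mFa} in the first term of \eqref{en} and \eqref{DFa} in the second. Below, $\epsilon>0$ is arbitrary.

\smallskip\noindent\emph{(i) Purely macroscopic terms.}
The commutator $[\p^\alpha,\cP]a$ and the macroscopic part of the last term of \eqref{en} are exactly the terms estimated in Lemma~\ref{escape}. By the choice of $n$, for every $j\le n$ they contribute at most
\[
\int w^2R^{-r}\big(C|a|_{n-1}^2-\Phi^{2j}|\nabla^ja|^2\big).
\]

\noindent\emph{(ii) Dissipative terms.}
Since $\m\p^\alpha G=0$, Lemma~\ref{GSl} gives $\br{\cL\p^\alpha G,\p^\alpha G}\le-c\nu|\p^\alpha G|_N^2$. Each $R^{|\beta|}\p^\beta M/M$ is a polynomial in $\bar v$ with bounded coefficients. So \eqref{G1} and \eqref{G2} give
\[
R^j|[\p^\alpha,\cL]G|_{N'}\lesssim\nu|G|_{N,j-1}.
\]
Also $|\p^\beta\varsigma|\lesssim R^{-|\beta|}\varsigma$. Hence $\p^\alpha(\cL G-\varsigma G)$ contributes at most $-c\,\cD_j+C\cD_{j-1}$.

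\smallskip\noindent\emph{(iii) The cubic term.}
The logarithmic derivative in \eqref{en} is $O(R^{-r}\br\tv^3)$, and
\begin{equation}\label{cubic}
R^{-r}\br\tv^3\le\epsilon\big(\nu\br\tv^\gamma+\varsigma\big)+C_\epsilon R^{\delta-r}.
\end{equation}
Indeed, if $\br\tv^{3-\gamma}\le R^{-\delta/2}$, the left-hand side is at most $R^{\delta/2}\nu\br\tv^\gamma$. Otherwise it is $O(R\varsigma)$, by the choice of $\ell$. This proves \eqref{cubic} for $R$ small. For $R$ bounded below, it follows from $2\ell>3$. So the part of the last term of \eqref{en} which is quadratic in $G$ contributes at most $\epsilon\cD_j+C_\epsilon\int w^2R^{\delta-r}|F|_j^2$.

\smallskip\noindent\emph{(iv) Mixed terms.}
All other terms not containing $S$ have an integrand bounded by
\[
Cw^2\big(R^{-r}|F|_j|G|_{N,j}+R^A|F|_j^2\big)\le w^2\big(\epsilon\nu|G|_{N,j}^2+C_\epsilon R^{\delta-r}|F|_j^2\big).
\]

\noindent\emph{(v) Source terms.}
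The source $S_1$ is tested only against $\p^\alpha G$, and is absorbed by $\epsilon\cD_j$. For $S_2$ we use Young's inequality, together with (i) and \eqref{cubic}. The price is $C_\epsilon\int w^2(\nu^{-1}|S_1|_{N',n}^2+R^r|S_2|_n^2)$.

\smallskip
Take $\epsilon$ small and form $\mathcal H=\sum_{j\le n}\Lambda_j\mathcal E_j$, with $\Lambda_0\gg\Lambda_1\gg\dots\gg\Lambda_n=1$. Then $\mathcal H\simeq\int w^2|F|_n^2$. Integrating in time and using \eqref{negl}, we obtain, uniformly in $t_1$,
\begin{equation}\label{high}
\sup_t\mathcal H+\int\cD_n\,dt\lesssim\mathcal H(t_0)+\|S\|_{\cG'}^2+\iint w^2R^{-r}|a|_{n-1}^2 .
\end{equation}

\subsection{Control of the hydrodynamic part and conclusion}
Let $\chi_1$ be a test function supported in $|x|<\eta/2$ and equal to $1$ for $|x|\le\eta/4$. On its support the two backgrounds coincide. We have $w_0^2L^rR^{-2r}\le L^{2\kappa}w^2\nu$. So \eqref{macro} gives
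\[
w_0^2L^r|\cP(\chi_1a)|_{n-1}^2\lesssim L^{2\kappa}w^2\big(\nu|G|_{N,n}^2+|F|_n^2\big)+R^{r-3\delta/2-d}|S_2|_n^2 .
\]
Assume that $F(t_0)=F_0+Me\cdot a^z$, and that $\pi\,\widetilde{\chi_1a}=0$ at time $t_1$. In the region $|x|\le\eta/4$, Lemma~\ref{dich} controls the last term of \eqref{high}, because $w^2R^{-r}\lesssim w_0^2L^{-r}$. In the region $|x|\ge\eta/4$, that term is $O(|t_0|\sup\mathcal H)$, and $w_0\lesssim w$. Finally $\int w^2|Me\cdot a^z|_n^2\lesssim|z|^2$. Therefore, with norms taken on $[t_0,t_1]$,
\begin{equation}\label{final}
|z|^2+\|F\|_\cG^2\lesssim\int(w^2+w_0^2)|F_0|_n^2+\|S\|_{\cG'}^2+o(1)\|F\|_\cG^2 ,
\end{equation}
and the last term is absorbed for $t_0$ small.

The map $z\mapsto\pi\,\widetilde{\chi_1a}|_{t=t_1}$ is affine, between spaces of the same finite dimension. By \eqref{final} with $F_0=S=0$, its linear part is injective. So it has a zero $z(t_1)$, which is bounded uniformly in $t_1$. Let $t_1\to0$ along a sequence for which $z(t_1)$ converges. The limit gives a solution on $[t_0,0)$ which satisfies the claimed estimate.

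By the second case of Lemma~\ref{dich}, \eqref{final} holds for every solution in $\cG$ on $[t_0,0)$. Hence $(z,F)$ is unique, and depends linearly on $(F_0,S)$. \qed

\appendix
\section{}

\subsection{Collision estimates}
We assume \eqref{kernel} and $-d/2<\gamma\le2$. In this subsection all functions depend on $v$ only. We use the weak form $\int Q(g,h)\phi=\int Bg_*h(\phi'-\phi)$ and the changes of variables of \cite{ADVW}:
\begin{align}
\iint\beta(\theta)|v-v_*|^\gamma\phi(v')\,d\sigma\,dv&=\iint\frac{\beta(\theta)}{\cos^{d+\gamma}(\theta/2)}|v-v_*|^\gamma\phi(v)\,d\sigma\,dv,\label{reg}\\
\iint\beta(\theta)|v-v_*|^\gamma\phi(v')\,d\sigma\,dv_*&=\iint\frac{\beta(\theta)}{\sin^{d+\gamma}(\theta/2)}|v-v_*|^\gamma\phi(v_*)\,d\sigma\,dv_*.\label{sing}
\end{align}
We fix $k_0>d+4$ so large that, by the Cauchy--Schwarz inequality,
\begin{equation}\label{conv}
\int|v-v_*|^\gamma\br{v_*}^4|g_*|\,dv_*\lesssim\|g\|_{k_0}\br v^\gamma .
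\end{equation}

\begin{lem}\label{dir}
We have
\begin{gather}
[h]^2:=\iint_{|v_1-v_2|\le1}\br{v_1}^\gamma\frac{(h(v_1)-h(v_2))^2}{|v_1-v_2|^{d+2s}}\,dv_1dv_2\lesssim\tn h^2,\label{Hs}\\
\fD_{|g|}(h)\lesssim\|g\|_{k_0}\tn h^2 .\label{Dg}
\end{gather}
Translations and dilations in a compact set act boundedly for $\tn\cdot$. So does multiplication by $\psi$, if $|\psi|+\br v|\nabla\psi|$ is bounded.
\end{lem}

\begin{proof}
The Carleman representation (see \cite{Si}) gives $\fD_\mu(h)=\iint\mathsf K(v,v')(h'-h)^2$, with
\[
\mathsf K(v,v')\simeq|v-v'|^{-d-2s}\int_{\substack{v_*\in v'+(v-v')^\perp\\|v_*-v'|\ge|v-v'|}}\mu_*|v-v_*|^{\gamma+2s+1}\,dv_* .
\]
Suppose that $|v-v'|\le\br{v'}$ and $|(v-v')\cdot v'|\lesssim|v-v'|$. Then the hyperplane passes at bounded distance from $0$, and $\mathsf K\gtrsim\br{v'}^{\gamma+2s+1}|v-v'|^{-d-2s}$.

In \eqref{Hs} it is enough to consider small $\rho=|v_1-v_2|$. Let $\lambda=\br{v_1}$ and
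\[
E=\{v:\ 2\lambda\rho\le|v-v_1|\le4\lambda\rho,\ |(v-v_1)\cdot v_1|\le|v-v_1|\}.
\]
Its measure is comparable to $(\lambda\rho)^d/\lambda$. For $v\in E$, the lower bound on $\mathsf K$ holds for both $v'=v_1$ and $v'=v_2$. Averaging over $E$,
\[
\lambda^\gamma\frac{(h(v_1)-h(v_2))^2}{\rho^{d+2s}}\lesssim\rho^{-d}\sum_{i=1,2}\int_E\mathsf K(v,v_i)(h(v)-h(v_i))^2dv .
\]
For fixed $(v,v_i)$ we have $\rho\simeq|v-v_i|/\br{v_i}$, so the integral of $\rho^{-d}$ over the other point is bounded. This proves \eqref{Hs}.

Next let $o_\rho(v)=\rho^{-d}\int_{|z|\le\rho}(h(v+z)-h(v))^2dz$. Then
\[
\int_0^1\!\!\int\br v^\gamma o_\rho\,dv\,\frac{d\rho}{\rho^{1+2s}}\lesssim[h]^2,
\]
and $(h(v_1)-h(v_2))^2\lesssim o_\rho(v_1)+o_\rho(v_2)$ whenever $|v_1-v_2|\le\rho$. In $\fD_{|g|}(h)$, put $\rho=C\theta\br{v_*}$ with $C$ large. The region $\rho>1$ contributes $O(\|g\|_{k_0}\|h\|_{\gamma/2}^2)$, by \eqref{reg} and \eqref{conv}. Let now $\rho\le1$.

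If $|v|\le4\br{v_*}$, then $|v'-v|\le\rho$, and $(h'-h)^2\lesssim o_\rho(v)+o_\rho(v')$.

If $|v|>4\br{v_*}$, we use Tanaka's coupling \cite{Ta}. For $|z|\le1$, rotate $\sigma$ by the minimal rotation taking the direction of $v-v_*$ to that of $v-z$. Let $v'_z$ be the outcome of the corresponding collision of $v$ with $z$. Then $|v'-v'_z|\le\rho$ and $|v-z|\simeq|v-v_*|$, and
\[
(h'-h)^2\lesssim(h(v'_z)-h(v))^2+o_\rho(v'_z)+o_\rho(v').
\]
Average over $z$. The first term gives $\fD_\mu(h)$. In both cases, the terms $o_\rho$ give $[h]^2$, by \eqref{reg} and \eqref{conv}. This proves \eqref{Dg}.

The statement on translations and dilations is \eqref{Dg} with $g$ a Maxwellian. The one on multipliers follows from $|\psi'-\psi|\lesssim\theta\br{v_*}$.
\end{proof}

By truncation and mollification, $C_c^\infty$ is dense in the space $\{\tn h+\|h\|_0<\infty\}$.

\begin{lem}\label{tri}
If $k_0$ is large enough, then for $k=0$ and for every $k\ge k_0$,
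\[
|(Q(g,h),\phi)_k|\le C_k\|g\|_{k_0}\tn h_k\tn\phi_k+C_*\|g\|_{k+\gamma/2}\|h\|_{k_0}\|\phi\|_{k+\gamma/2}.
\]
The constant $C_*$ does not depend on $k$, and the last term is absent for $k=0$. The bound is uniform under truncation of $b$ to $\theta>1/j$.
\end{lem}

\begin{proof}
Let $k=0$ and fix $v_*$. Write $v=v_*+e^u\omega$ with $|\omega|=1$. Then $v'=v_*+\cos(\theta/2)e^u\omega'$, where $\omega'$ makes the angle $\theta/2$ with $\omega$. Set $H=e^{(d+\gamma)u/2}h$, and define $\Psi$ from $\phi$ in the same way.

Up to $O(\|H\|_{L^2}\|\Psi\|_{L^2})$, the form $\iint Bh(\phi-\phi')\,d\sigma\,dv$ is diagonal after a Fourier transform in $u$ and an expansion in spherical harmonics. Its symbol is
\[
\mathsf s=\int b\,\big(1-P_l(\theta)e^{i\zeta\log\cos(\theta/2)}\big)d\sigma,\qquad P_l(\theta)\in[-1,1].
\]
By \eqref{kernel}, $|\im\mathsf s|\lesssim|\zeta|^s$ and
\[
1+\re\mathsf s\ge1+\int b\,\big(1-|\cos(\zeta\log\cos\tfrac\theta2)|\big)d\sigma\gtrsim|\zeta|^s .
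\]
So $|\mathsf s|\lesssim1+\re\mathsf s$, and the truncated symbols obey the same bound. By \eqref{reg}, the quadratic form of $\re\mathsf s$ equals $\frac12\iint B(h'-h)^2d\sigma\,dv+O(\|H\|_{L^2}^2)$. Integrate against $|g_*|$ and use the Cauchy--Schwarz inequality, \eqref{Dg} and \eqref{conv}.

For $k\ge k_0$ put $m=\br v^k$, $H=mh$ and $\Psi=m\phi$. Then
\[
(Q(g,h),\phi)_k-(Q(g,H),\Psi)_0=\int Bg_*h\,(m'-m)\Psi'.
\]
Where $\theta\br{v_*}$ is small, $|m'-m|\le C_km\theta\br{v_*}$, and the azimuthal mean of $m'-m$ is at most $C_km\theta^2\br{v_*}^2$ in absolute value. Writing $\Psi'=(\Psi'-\Psi)+\Psi$ and using \eqref{Dg}, this region contributes at most $C_k\|g\|_{k_0}\|H\|_{\gamma/2}\tn\Psi$.

In the remaining region $\int b\,d\sigma\lesssim\br{v_*}^{2s}$. Since $\br{v'}\le2\br v+\sin\frac\theta2\br{v_*}$,
\[
m'+m\le C_km+(1.1\sin\tfrac\theta2)^km_* .
\]
The first term gives the same bound as before. For the second, use the Cauchy--Schwarz inequality at fixed $\theta$, then \eqref{sing} and \eqref{conv}. We find at most
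\[
C\int b\,(1.1\sin\tfrac\theta2)^k\sin^{-\frac{d+\gamma}2}\tfrac\theta2\,d\sigma\;\|h\|_{k_0}\|mg\|_{\gamma/2}\|\Psi\|_{\gamma/2}.
\]
As $1.1\sin(\pi/4)<1$, the angular integral is bounded uniformly in $k\ge k_0$. We have thus proved
\begin{multline}\label{comm}
|(Q(g,h),\phi)_k-(Q(g,H),\Psi)_0|\\
\le C_k\|g\|_{k_0}\|h\|_{k+\gamma/2}\tn\phi_k+C_*\|g\|_{k+\gamma/2}\|h\|_{k_0}\|\phi\|_{k+\gamma/2},
\end{multline}
and the lemma follows.
\end{proof}

Large polynomial weights produce dissipation, as in \cite{HTT2,AMSY} for $d=3$.

\begin{lem}\label{diss}
Let $M$ range over a compact family of Maxwellians. There is $k_1>k_0+d$ such that for every $k\ge k_1$ there are $c_k,C_k,\eta_k>0$ with the following property. If $\|g_1-M\|_{k_0}\le\eta_k$ and $\|g_2\|_{k_0}\le\|M\|_{k_0}+1$, then
\[
(Q(g_1,h)+Q(h,g_2),h)_k\le-c_k\tn h_k^2+C_k\big(1+\tn{g_1}_k^2+\tn{g_2}_k^2\big)\|h\|_{k_0}^2 .
\]
If $g_1=g_2=M$, the last term can be replaced by $C_k\int_{|v|\le C_k}h^2$.
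\end{lem}

\begin{proof}
With $m=\br v^k$ we have the identity
\begin{multline*}
2(Q(M,h),h)_k=-\int BM_*m'^2(h'-h)^2+\int BM_*\big((mh)'^2-(mh)^2\big)\\
+\int BM_*h^2(m'^2-m^2).
\end{multline*}
By \eqref{reg}, the second term is at most $C\|h\|_{k+\gamma/2}^2$, with $C$ independent of $k$. By dominated convergence, as $|v|\to\infty$,
\[
\frac1{\br v^\gamma m^2}\iint BM_*(m'^2-m^2)\,d\sigma\,dv_*\longrightarrow-\int M\,dv\int b\,(1-\cos^{2k}\tfrac\theta2)\,d\sigma .
\]
The limit tends to $-\infty$ with $k$, since $b$ is not integrable. So
\[
(Q(M,h),h)_k\le-2\lambda_k\|h\|_{k+\gamma/2}^2+C_k\|h\|_0^2,\qquad\lambda_k\to\infty .
\]
On the other hand, \eqref{comm}, the identity above with $k=0$, and Lemma~\ref{dir} give
\[
(Q(M,h),h)_k\le-c\tn h_k^2+C_k\|h\|_{k+\gamma/2}^2 .
\]
A convex combination of the two inequalities yields
\[
(Q(M,h),h)_k\le-3c_k\tn h_k^2-\lambda_k\|h\|_{k+\gamma/2}^2+C_k\|h\|_0^2 .
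\]
Apply Lemma~\ref{tri} to $Q(g_1-M,h)$ and to $Q(h,g_2)$. The term $C_*\|g_2\|_{k_0}\|h\|_{k+\gamma/2}^2$ is absorbed by $\lambda_k$ for $k$ large. The others are handled by taking $\eta_k$ small and by Young's inequality.

For the last assertion, use $\|h\|_{k_0}^2\le\epsilon\|h\|_{k+\gamma/2}^2+C_\epsilon\int_{|v|\le C_\epsilon}h^2$.
\end{proof}

We turn to Gaussian weights. Let $\Gamma(g,h)=\mu^{-1/2}Q(\sqrt\mu g,\sqrt\mu h)$. We quote two results from \cite[Theorems 2.1 and 8.1]{GS}, which hold in every dimension $d\ge2$ for $\gamma>\max(-d,-d/2-2s)$. First,
\begin{equation}\label{G1}
|(\Gamma(g,h),\phi)_0|\lesssim\|g\|_0\,|h|_N|\phi|_N .
\end{equation}
Second, if $g$ is orthogonal to $\sqrt\mu$, $v\sqrt\mu$ and $|v|^2\sqrt\mu$, then
\begin{equation}\label{G0}
-(\Gamma(\sqrt\mu,g)+\Gamma(g,\sqrt\mu),g)_0\gtrsim|g|_N^2 .
\end{equation}

\begin{lem}\label{GSl}
In addition to \eqref{G1} and \eqref{G0}, the following hold.
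\begin{enumerate}
\item Translations and dilations in a compact set, and multiplication by a bounded Lipschitz function, act boundedly on $N$.
\item $\tn h\lesssim|h|_N$, and $|\psi h|_N\lesssim\tn h$ for every Schwartz function $\psi$.
\item If $\psi/\sqrt\mu$ is a polynomial, then
\begin{equation}\label{G2}
|(\Gamma(g,\psi),\phi)_0|\lesssim|g|_N|\phi|_N .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that these affine maps change $\mathrm d$ by a bounded factor, that $|v-v'|\le\mathrm d$, and that $\int_{\mathrm d\le C}\mathrm d^{2-d-2s}dv'\lesssim\br v^{-1}$.

The second inequality in (2) follows from \eqref{Hs}. For the first, \eqref{G1} gives
\[
\int B\big(\sqrt{\mu'_*}\,h'-\sqrt{\mu_*}\,h\big)^2=-2(\Gamma(\sqrt\mu,h),h)_0\lesssim|h|_N^2 .
\]
It remains to use $\iint B(\sqrt{\mu'_*}-\sqrt{\mu_*})^2d\sigma\,dv_*\lesssim\br v^{\gamma+2s}$, which follows by splitting at $\theta|v-v_*|=1$.

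For (3), write
\[
(\Gamma(g,\psi),\phi)_0=(Q(\sqrt\mu g,\psi),\phi)_0+\int Bg_*\psi\,\big(\sqrt{\mu'_*}-\sqrt{\mu_*}\big)\phi' .
\]
The first term is covered by Lemma~\ref{tri} and (2). Every point $z$ of the segment $[v_*,v'_*]$ satisfies $|v_*|\lesssim|v|+|z|$. Hence $\psi(\sqrt{\mu'_*}-\sqrt{\mu_*})$ is $O(\theta(\mu\mu_*)^c)$ for some $c>0$, and its azimuthal mean is $O(\theta^2(\mu\mu_*)^c)$. Writing $\phi'=(\phi'-\phi)+\phi$ and using \eqref{Dg}, we bound the second term by $C\|\mu^{c/2}g\|_0\tn\phi$.
\end{proof}

\subsection{Two general lemmas}

\begin{lem}\label{lions}
Let $\mathcal V\subset L^2(\R^d_v)$ be a Hilbert space in which $C_c^\infty$ is dense. Assume that smooth cutoffs at scale $j$ act on $\mathcal V$ and converge strongly to the identity as $j\to\infty$. Let $\mathfrak a(t,x)$ be a bounded measurable family of forms on $\mathcal V$, with $\mathfrak a(g,g)\ge c\|g\|_{\mathcal V}^2-C\|g\|_0^2$.

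Then, on a compact time interval, the problem $Dg+\mathfrak ag=S\in L^2_{t,x}\mathcal V'$ with datum in $L^2_{x,v}$ has a unique solution in $L^2_{t,x}\mathcal V$. Every $g\in L^2_{t,x}\mathcal V$ with $Dg\in L^2_{t,x}\mathcal V'$ is continuous in time with values in $L^2_{x,v}$, and $\frac d{dt}\|g\|_{L^2}^2=2\br{Dg,g}$.
\end{lem}

\begin{proof}
Existence follows from the theorem of J.-L.~Lions \cite[Chapter III]{Li}. Truncations in $v$ and in the frequency of $x$ commute with $D$. After such truncations, $v\cdot\nabla_x$ is bounded and skew-adjoint, and the identity is the classical one. Applying it to differences of truncations, we may pass to the limit. Uniqueness follows from the identity.
\end{proof}

\begin{lem}\label{nev}
Let $\Delta\not\equiv0$ be bounded and holomorphic in $\re\kappa>0$. Then the number of its zeros in $[1,Y]$, and the integral $\int_1^Y|\im(\Delta'/\Delta)|\,d\kappa$, are both $o(Y)$ as $Y\to\infty$.
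\end{lem}

\begin{proof}
The zeros $z$ satisfy the Blaschke condition $\sum\re z/(1+|z|^2)<\infty$, which gives the first assertion.

Write $\Delta$ as a Blaschke product times $e^H$, with $\re H$ bounded above. By the Julia--Wolff--Carath\'eodory theorem, $H'$ has a real limit along the positive axis. So $H$ contributes $o(Y)$ to the integral. The Blaschke factor of $z$ contributes
\[
\int_1^Y\frac{4\kappa\,\re z\,|\im z|}{|\kappa-z|^2|\kappa+\bar z|^2}\,d\kappa\lesssim\frac{\re z}{1+|z|}\min\Big(1,\frac{Y^2}{|z|^2}\Big).
\]
Divide by $Y$, sum over $z$, and use dominated convergence.
\end{proof}

\end{document}
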